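\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\osc}{osc}

\title{Ellipticity and the dimension of elliptic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study divergence form operators with bounded measurable coefficients of ellipticity ratio $\Lambda$ in arbitrary bounded domains of $\R^n$, $n\ge3$. We prove that the supremum of the dimensions of their elliptic measures is $n-b_n(\Lambda)$, where $b_n(\Lambda)$ is comparable to $\Lambda^{-(n-1)/2}$. This is the sharp form of Bourgain's theorem for elliptic measure, up to dimensional constants. We also show that $b_n(\Lambda)\ge e^{-C\Lambda}$ with $C$ independent of $n$. For continuous or $W^{1,1}$ coefficients the ellipticity plays no role: the optimal bound is that of the Laplacian.
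\end{abstract}

\section{Introduction}

A basic question about an elliptic operator is how much its elliptic measure says about the set that carries it. Toro and Zhao \cite{TZ} proved that in a uniform domain with Ahlfors regular boundary, the $A_\infty$ property forces the boundary to be rectifiable if the coefficients are continuous or in $W^{1,1}$. Further results of this kind are in \cite{AM}, \cite{HMMTZ} and \cite{MMP}. All of them assume some regularity of the coefficients, and David and Mayboroda \cite{DM} showed that such an assumption is needed. Without it, a restriction on the dimension of the measure still survives. In this paper we determine the size of that restriction.

The dimension $\dim\omega$ of a measure $\omega$ is the least Hausdorff dimension of a Borel set of full measure. Planar harmonic measure has dimension at most $1$ \cite{JW}. In $\R^n$, $n\geq 3$, the supremum of the dimensions of harmonic measures is written $n-b_n$. Bourgain \cite{Bo} proved that $b_n>0$, and Wolff \cite{W} that $b_n<1$. Explicit bounds were given in \cite{BG} and \cite{ABG}. Very recently it was shown that $b_n\ge2/3$ for all $n$ \cite{Gap}, and Badger and Jain \cite{BJ} proved that $b_n>1-e^{-2}$. These results concern the Laplacian. Sweezy \cite{S1,S2} found elliptic measures of dimension arbitrarily close to $n$, so any bound for general operators must depend on the ellipticity. In the plane this dependence can be studied with quasiconformal maps and Astala's theorem (see \cite{As}, \cite{Gu}). That method is not available for $n\ge3$, and to our knowledge the correct order was unknown.

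Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded domain. Let $A$ be a measurable real symmetric matrix with
\begin{equation}\label{UE}
|\xi|^2\le A(X)\xi\cdot\xi\le\Lambda|\xi|^2\qquad\text{for all }X,\xi\in\R^n,
\end{equation}
and let $\omega_A$ be the elliptic measure of $-\divg(A\nabla)$ in $\Omega$. Define $b_n(\Lambda)$ by
\[
n-b_n(\Lambda)=\sup_{\Omega,\,A}\dim\omega_A ,
\]
so that $b_n(1)=b_n$.

\begin{theorem}\label{thm:sharp}
For every $n\ge3$ there is a constant $C_n$ such that
\[
C_n^{-1}\Lambda^{-\frac{n-1}2}\le b_n(\Lambda)\le C_n\Lambda^{-\frac{n-1}2}\qquad\text{for all }\Lambda\ge1 .
\]
\end{theorem}

Our second result shows that the dimension-free gap discovered in \cite{Gap} and \cite{BJ} is a consequence of ellipticity alone.

\begin{theorem}\label{thm:free}
There is an absolute constant $C$ such that $b_n(\Lambda)\ge e^{-C\Lambda}$ for all $n\ge3$ and $\Lambda\ge1$.
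\end{theorem}

By Theorem \ref{thm:sharp}, the exponential cannot be replaced by a power of $\Lambda$. We do not know whether the rate $e^{-C\Lambda}$ is optimal.

Finally we return to the coefficients of \cite{TZ}. For $q\in\pO$ put
\[
\osc(q,r)=\inf_{A_0}\ r^{-n}\int_{B(q,r)\cap\Omega}|A-A_0|,
\]
where $A_0$ ranges over the constant symmetric matrices satisfying \eqref{UE}.

\begin{theorem}\label{thm:reg}
Given $\eps>0$ there is $\eta=\eta(n,\Lambda,\eps)>0$ with the following property. If $\limsup_{r\to0}\osc(q,r)\le\eta$ for all $q\in\pO$ outside a set of Hausdorff dimension at most $n-1$, then $\dim\omega_A\le n-b_n+\eps$.

In particular $b_n(\Lambda)\to b_n$ as $\Lambda\to1$. Moreover $\dim\omega_A\le n-b_n$, whatever the value of $\Lambda$, if $A\in C(\overline\Omega)$ or if $A$ agrees in $\Omega$ with a matrix in $W^{1,1}(\R^n)$.
\end{theorem}

Combined with \cite{BJ}, this gives $\dim\omega_A<n-1+e^{-2}$ for continuous and $W^{1,1}$ coefficients.

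The lower bound in Theorem \ref{thm:sharp} is proved in Section \ref{sec:decay}. It follows Bourgain's alternative between small content and decay, with an energy estimate in place of the maximum principle. The exponent $n-1$ arises as it does for mean porous sets (\cite{JM}, \cite{KR}). Cutoffs adapted to good radii were used in \cite{BS}.

The examples, in Sections \ref{sec:tree} and \ref{sec:flow}, take most of the work. A tube of length $1$ and radius $\Lambda^{-1/2}$ can conduct flux along its whole length, and its volume is about $\Lambda^{-(n-1)/2}$. This suggests a nearly space-filling tree of such tubes. However, a fixed share of the flux leaks towards the wall of each tube, and this concentration would lower the dimension. We collect the leak with thicker tubes, arranged so that their total volume is still of the right order. Theorems \ref{thm:free} and \ref{thm:reg} are proved in Sections \ref{sec:free} and \ref{sec:reg}.

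\section{Preliminaries}

We recall some standard facts, valid in any bounded domain (see \cite{GW}, \cite{HKM}). Fix $X_0\in\Omega$ and write $\omega=\omega_A^{X_0}$. Let $u$ be the Green function with pole $X_0$, extended by zero. Then $u\in W^{1,2}_{loc}(\R^n\setminus\{X_0\})$, and $u$ tends to $0$ at every regular boundary point. The irregular points form a set of zero capacity, and $\omega$ does not charge such sets. For Lipschitz $\varphi$ with compact support in $\R^n\setminus\{X_0\}$,
\begin{equation}\label{riesz}
\int\varphi\,d\omega=-\int A\nabla u\cdot\nabla\varphi .
\end{equation}
The right side is unchanged if we add to $\varphi$ a function in $W_0^{1,2}(\Omega)$ that vanishes near $X_0$. For the same $\varphi$ and for $\lambda>0$ we also have
\begin{equation}\label{cacc}
\int\varphi^2A\nabla u\cdot\nabla u\le4\Lambda\int u^2|\nabla\varphi|^2,
\qquad
\int_{\{u<\lambda\}}A\nabla u\cdot\nabla u=\lambda .
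\end{equation}
We often use the inequality $|A\xi|^2\le\Lambda A\xi\cdot\xi$.

\begin{lemma}\label{lem:sup}
If $q\in\pO$ is regular and $X_0\notin B(q,3r)$, then
\[
\sup_{B(q,r)}u\le C(n,\Lambda)\int_{B(q,2r)}|q-y|^{2-n}\,d\omega(y).
\]
\end{lemma}

\begin{proof}
Let $w$ be the solution in $B=B(q,2r)$ with boundary values $u$. Then $w-u$ is the Green potential of $\omega$ in $B$, so $0\le w-u\le C\int_B|\cdot-y|^{2-n}d\omega(y)$ a.e. Average over $B(q,t)$ and let $t\to0$. Since the Newtonian kernel is superharmonic, $w(q)\le C\int_B|q-y|^{2-n}d\omega(y)$. Now apply Harnack's inequality to $w$.
\end{proof}

\begin{lemma}\label{lem:E}
Suppose $\dim\omega>s>n-2$. Then there are a compact set $E\subset\spt\omega$ of regular points with $\omega(E)>0$, and a constant $C_E$, such that $\omega(B(q,r))\le C_Er^s$ for all $q\in E$ and $r>0$. Moreover $u\le C_E\dist(\cdot,E)^{s-n+2}$ near $E$.
\end{lemma}

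\begin{proof}
The set where $\limsup_{r\to0}r^{-s}\omega(B(q,r))=\infty$ has zero $\mathcal H^s$ measure \cite[Theorem 6.9]{Ma}, so it does not carry $\omega$. This gives $E$. The bound on $u$ follows from Lemma \ref{lem:sup}.
\end{proof}

\section{Energy decay and the lower bound for $b_n(\Lambda)$}\label{sec:decay}

In this section $C$ depends only on $n$. We write $\cE(S)=\int_SA\nabla u\cdot\nabla u$.

\begin{defn}
Let $0<b\le1$ and $s=n-b$. For a half-open dyadic cube $Q$, let $\mathcal M(Q)$ be the infimum of $\sum\ell(Q_i)^s$ over the dyadic covers of $Q\setminus\Omega$. We call $Q$ \textbf{full} if $\mathcal M(Q)=\ell(Q)^s$, and \textbf{thin} if $\mathcal M(Q)<\frac12\ell(Q)^s$.
\end{defn}

If $Q$ is not thin, then $\mathcal H^{n-1}_\infty(\overline Q\setminus\Omega)\ge\ell(Q)^{n-1}/C$, so $\overline Q\setminus\Omega$ has capacity at least $\ell(Q)^{n-2}/C$. For such cubes, away from the pole, the capacitary Poincar\'e inequality \cite{Maz} gives
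\begin{equation}\label{poinc}
\int_Qu^2\le C\ell(Q)^2\int_{2Q}|\nabla u|^2 .
\end{equation}

\begin{prop}\label{prop:decay}
There is $c_1=c_1(n)\in(0,\frac12]$ such that for each $H\ge1$ the following holds with $b=c_1/N$, for some positive integer $N=N(n,H,\Lambda)\le C(n,H)\Lambda^{(n-1)/2}$. Let $Q$ be full, with $X_0\notin4Q$. Then the dyadic subcubes $Q'$ of side $4^{-N}\ell(Q)$ satisfying
\begin{equation}\label{good}
\cE(3Q')\le2^{-HN}\cE(3Q)
\end{equation}
fill at least three quarters of $Q$.
\end{prop}

\begin{proof}
Assume $\ell(Q)=1$. Let $\theta=\theta(n,H)$ be small, and let $\sigma$ be a power of $2$ with $\theta/2<\sigma\sqrt\Lambda\le\theta$. Let $N$ be an even integer comparable to $C_2\sigma^{1-n}$, with $C_2=C_2(n)$ large. In particular $2^{-N}\le\sigma$.

Let $\cT$ be the family of maximal thin subcubes of $Q$ of side at least $4^{-N}$, and let $V$ be their total volume. Cover the rest of $Q$ by cubes of side $4^{-N}$. Since $Q$ is full, $1\le4^{bN}(1-V/2)$. Hence $V\le4c_1$.

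For $N/2\le k<N$ let $S_k(x)=2^k\sum\diam T$. The sum is over those $T\in\cT$ that meet $B(x,2^{1-k})$ and satisfy $\sigma2^{-k}\le\ell(T)<2^{-k}$. Then
\[
\int\sum_kS_k\le C\sum_{T\in\cT}\ell(T)\sum_{k:\,2^{-k}\le\ell(T)/\sigma}2^{-k(n-1)}\le C\sigma^{1-n}V .
\]
Remove from $Q$ the cubes $5T$, the points within $2^{1-N/2}$ of $\partial Q$, and the points where $\sum_kS_k>N/16$. The volume removed is at most $C(c_1+2^{-N/2}+\sigma^{1-n}/N)$. This is at most $1/4$ for suitable $c_1$ and $C_2$.

Let $x$ be a remaining point. For at least $N/4$ values of $k$ we have $S_k(x)\le1/4$. Fix one of them and put $r=2^{-k}$. Every thin cube of side $\sigma r$ that meets $B(x,2r)$ lies in a cube counted in $S_k(x)$. So the set $I$ of those $t\in(r,3r/2)$ for which $\partial B(x,t)$ meets no thin cube of side $\sigma r$ has measure at least $r/4$. Take $\varphi$ radial about $x$, equal to $1$ on $B(x,r)$, with radial derivative $-1_I/|I|$. By \eqref{cacc} and \eqref{poinc},
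\[
\cE(B(x,r))\le C\Lambda\sigma^2\cE(B(x,2r))\le C\theta^2\cE(B(x,2r)).
\]
Choose $\theta$ so that $C\theta^2\le2^{-4H}$. Then $\cE(B(x,2^{1-N}))\le2^{-HN}\cE(Q)$. The cube $Q'$ containing $x$ has $3Q'\subset B(x,2^{1-N})$, so it satisfies \eqref{good}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:sharp}]
Take $H=4(n+2)/c_1$. Start from a dyadic cube $Q_0$ with $X_0\notin4Q_0$ and give it weight $1$. We build a weighted tree of cubes.

If $Q$ is not full, its children are disjoint proper dyadic subcubes $Q'$ that cover $Q\setminus\Omega$ and satisfy $\sum\ell(Q')^s\le\ell(Q)^s$. Each receives the fraction $(\ell(Q')/\ell(Q))^s$ of the weight of $Q$.

If $Q$ is full, its children are all its subcubes of side $4^{-N}\ell(Q)$. We call those satisfying \eqref{good} good, and give each the fraction $\frac12|Q'|/|Q|$. Each of the others receives $2|Q'|/|Q|$. These fractions add up to at most $1$. Since $4^{bN}\le2$, they are at least $\frac14(\ell(Q')/\ell(Q))^s$ and $(\ell(Q')/\ell(Q))^s$ respectively.

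Each $q\in Q_0\cap\pO$ lies in a chain $Q_0\supset Q_1\supset\cdots$. Put $\ell_j=\ell(Q_j)/\ell(Q_0)$, and let $G_j$ count the good cubes among $Q_1,\dots,Q_j$. The weight of $Q_j$ is at least $4^{-G_j}\ell_j^s$.

For $\omega$-a.e.\ $q$ we have $\liminf_{r\to0}r^{-n}\omega(B(q,r))>0$. By \eqref{riesz}, $\omega(B(q,r/2))^2\le C\Lambda r^{n-2}\cE(B(q,r))$. Hence $2^{-HNG_j}\ge c(q)\ell_j^{n+2}$ for some $c(q)>0$, which gives $4^{-G_j}\ge c'(q)\ell_j^{b/2}$. So the weight of $Q_j$ is at least $c'(q)\ell_j^{n-b/2}$. The weights in each generation add up to at most $1$. Therefore each set $\{q:c'(q)\ge1/i\}$ has finite $\mathcal H^{n-b/2}$ measure, and $\dim\omega\le n-c_1/(2N)$.
\end{proof}

\section{Trees of tubes}\label{sec:tree}

In this section and the next, distances and balls refer to the maximum norm. Put $\kappa=n^2+1$ and $\Gamma=10^6$. We fix a large odd integer $m$ and then a small $\eta>0$, both depending only on $n$. Set $M=m^n$ and $\eps_1=M^{-3}$. The only free parameter is $\delta\in(0,\eps_1]$. The constants $C$, and those implicit in $\lesssim$ and $\sim$, do not depend on $\delta$.

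For $j\in\Z$ let $h_j=m^{-j}$, and let $e_j$ be the basis vector whose index is congruent to $j$ modulo $n$. Define the box
\[
Q(p,j)=\{X:\ |(X-p)\cdot e_k|<h_k/2\ \text{ for }j\le k<j+n\}.
\]
Up to a null set, it is the disjoint union of its $M$ slices $Q(p+ih_{j+n}e_j,\,j+1)$, $|i|<M/2$.

\begin{defn}
A \textbf{tube} $W$ has a base point $p$, a generation $j$, a direction $e=\pm e_j$ and a ratio $\eps\in[\delta,\eps_1]$. We set
\[
h=h_j,\qquad R=\eps h,\qquad L=\max\{l\ge1:\eps M^{l-1}\le\eps_1\},\qquad g=j+nL .
\]
Thus $\eps_1M^{-L}<\eps\le M^{-L-2}$. As a set,
\[
W=\{p+se+Y:\ Y\perp e,\ |Y|<R,\ s_*<s<h/2-h_g/4\},
\]
where $s_*\ge0$ is such that the face $s=s_*$ lies on the boundary of the parent of $W$. This face is the \textbf{footprint} of $W$. The other faces are \textbf{exposed}.
\end{defn}

Each tube comes with a box $N(p)=Q(p,g_0)$, where $j<g_0\le g$. It has two kinds of children, whose parameters we mark with a prime.

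\smallskip\noindent\emph{Branches.} The \textbf{nodes} of $W$ are the points $q=p+se\notin N(p)$ with $s\in h_g\Z\cap(0,h/2)$. The level $l(q)\in[1,L]$ is the least $l$ with $s\in M^{-l}h\Z$. Put $N(q)=Q(q,g)$. A node of level $l$ is the base point of $2(n-1)$ branches, with
\begin{equation}\label{rule}
j'=j+n(l-1)+k\ \ (1\le k<n),\qquad e'=\pm e_{j'},\qquad
\eps'=\max\{\delta,\tfrac18m^{(n-1)(l-1)}\eps\}.
\end{equation}
Since $\eps'\le M^{l-1}\eps$, we have $\eps'\le\eps_1$ and $L'\ge L-l+1$. Hence $j'<g<g'$. Also $R'\le R/m$.

\smallskip\noindent\emph{Sprouts.} Put $s_i=\eta^{2i}m^{-L}R$. For $i=1,2,\dots$ in turn, call a point of an exposed face \emph{$i$-admissible} if its distance is at least $s_i$ from the edges of that face, from the footprints of the branches, and from the footprints of the sprouts of order less than $i$. On each exposed face choose a maximal $s_i$-separated set of $i$-admissible points. Each chosen point $p'$ is the base point of a sprout of order $i$, directed along the outer normal, with
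\[
\eps'=\eps_1,\qquad \eta s_i/M<h_{j'}\le\eta s_i,\qquad N(p')=Q(p',j'+1).
\]

The construction starts from $W_0=(-1,1)^n$, for which $h=R=1$ and $L=0$. All its faces are exposed, and its only children are sprouts. In all cases $h'\le h/m$, so the descendants of $W$ lie within $Ch$ of $W$. For $W\ne W_0$ define the \textbf{territory} of $W$ and its volume by
\[
\cT(W)=\bigcup_{q\text{ node of }W}Q\big(q,\,j+n(l(q)-1)+1\big),\qquad V=|\cT(W)| .
\]

\begin{lemma}\label{lem:geom}
(i) Up to a null set, $\cT(W)$ is the disjoint union of the boxes $N(q)$ of its nodes and the territories of its branches. Moreover $\frac13|Q(p,j)|\le V\le|Q(p,j)|$, and
\begin{equation}\label{vol}
\sum_q|N(q)|\le3M^{-(n-1)L}V,\qquad\sum_{\text{branches of level }l}V'\le3M^{-(n-1)(l-1)}V .
\end{equation}
(ii) The tubes are pairwise disjoint.
\end{lemma}

\begin{proof}
(i) Repeated slicing assigns to a.e.\ $X\in Q(p,j)$ a sequence of boxes $Q(p_k,k)\ni X$. Here $p_j=p$, and the step $p_{k+1}-p_k$ is parallel to $e_k$. Expand the coordinate $s$ of a node in base $M$, with digits in $(-M/2,M/2)$. This shows that $X\in\cT(W)$ exactly when the first nonzero step has direction $e$ and index $k<g_0$.

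For such $X$ there are two cases. If the centers stay on the axis of $W$ up to $p_g$, then $p_g$ is a node and $X\in N(p_g)$. Otherwise they first leave the axis from a node $q$, in a step of index less than $g$. By the same description, $X$ then lies in the territory of exactly one branch, and that branch is based at $q$. Conversely, almost every point of these boxes and territories arises in this way.

The territory contains $(M-1)/2$ slices of $Q(p,j)$, which gives the bound on $V$. The sets in \eqref{vol} lie in the boxes obtained by shrinking the cross-section of $Q(p,j)$ by the factors $M^{-L}$ and $M^{1-l}$.

(ii) A \emph{block} consists of a sprout $Y_0$, its branches, their branches, and so on. By (i), the boxes $N(q)$ of all the nodes in a block are disjoint subsets of $\cT(Y_0)$. If $q$ is a node of $W$, the sides of $N(q)$ exceed $MR$. So the $R$-neighborhood of $W$ is covered by the closures of $N(p)$ and of the boxes of its nodes. It follows that, within the block, $N(q)$ meets only the tube carrying $q$ and the branches based at $q$. These branches are attached to different faces. Hence the tubes of a block are disjoint. It also follows that the base point of a sprout of order $i$ of $W$ is at distance at least $s_i$ from the other tubes of the block.

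For a sprout $Y$, let $\operatorname{ht}(X)$ be the signed height of $X$ above the plane of its footprint. Put
\[
\cR(Y)=\overline{\cT(Y)}\cup\{X:\ \operatorname{ht}(X)>0,\ \dist(X,Y)\le\min(R_Y,\operatorname{ht}(X))\}.
\]
This set contains the block of $Y$. If $Y$ has order $i$, it lies within $2\eta s_i$ of the base point of $Y$.

Consider the sprouts $Y$ of the tubes in the block of $Y_0$. By the above, their sets $\cR(Y)$ miss the block and lie in $\cR(Y_0)$. Two of these sets are disjoint by separation of the base points, unless the sprouts $Y,Y'$ stand on the same face and have orders $i<i'$. In that case $\cR(Y')$ has height at most $2\eta s_{i'}$ and distance at least $s_{i'}/2$ from $Y$. Since $\cT(Y)$ has height at least $\eta s_i/(2M^2)>s_{i'}$, the two sets are again disjoint. The same argument applies to the sprouts of $W_0$. Induction on the blocks proves (ii).
\end{proof}

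Next we give each tube a mass $\mu_W$ and a height $\lambda_W$. Put $\delta_W=\eps_1$ if $W$ is a sprout, and $\delta_{W'}=\min(\delta_W,\eps')$ if $W'$ is a branch of $W$. Then $\delta\le\delta_W\le\eps$. For $W\ne W_0$ we require
\begin{equation}\label{lam}
\lambda_W=\delta_W^2\,\mu_W\,hR^{1-n},\qquad\text{so that}\qquad\lambda_WhR^{n-3}\le\mu_W .
\end{equation}
We write $\mu,\lambda$ for the values on $W$ and $\mu',\lambda'$ for those on a child.

Start with $\lambda_{W_0}=1$. For a sprout of $W$ set $\lambda'=\lambda(\Gamma R'/R)^\kappa$. By \eqref{lam} this forces $\mu'=\lambda'(R')^{n-2}/\eps_1$. There are at most $ChR^{n-2}s_i^{1-n}$ sprouts of order $i$. Their total mass is therefore at most $C\lambda hR^{n-3}(s_i/R)^{n^2}$, with $C$ independent of $\eta$. Let $\mu_{W_0}<\infty$ be the total mass of the sprouts of $W_0$. For $W\ne W_0$ and small $\eta$ we get
\begin{equation}\label{sprout}
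\sum_{\text{sprouts of order }i}\mu'\le4^{-i}M^{-nL}\mu .
\end{equation}
We share the rest of $\mu$ among the branches in proportion to $V'$. Thus $\mu=\sum\mu'$, summed over all children. Finally, define the \textbf{depth} of a child by
\[
\rho'=R(\lambda'/\lambda)^{1/\kappa}.
\]

\begin{lemma}\label{lem:sep}
The children of a tube have the following properties.
\begin{enumerate}
\item[(a)] A branch of level $l$ has $\mu'\sim M^{-nl}\mu$ and $m^{-l}R\lesssim\rho'\le m^{1-l}R/(2\Gamma)$. A sprout of order $i$ has $\mu'\sim\lambda's_i^{n-2}$ and $s_i\lesssim\rho'\le\eta s_i$.
\item[(b)] $\Gamma R'\le\rho'\lesssim R'$ and $\rho'\le h'/4$.
\item[(c)] The footprint of a child is at distance at least $\Gamma\rho'$ from the edges of its face. Two footprints on the same face are at distance at least $\Gamma\min(\rho',\rho'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a branch as in \eqref{rule}, write $\approx$ for comparability with constants independent of $m$. By Lemma \ref{lem:geom} and \eqref{sprout}, $\mu'/\mu\approx(h'/h)^n$. Also $\delta_{W'}\approx\delta_W$ and $\eps'/\eps\approx m^{(n-1)(l-1)}$. Since $2n+(n-1)^2=\kappa$,
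\[
\frac{\lambda'}{\lambda}\approx\Big(\frac{h'}h\Big)^2\Big(\frac{\eps}{\eps'}\Big)^{n-1}\approx m^{-\kappa(l-1)-2k},\qquad
\rho'\approx m^{1-l-2k/\kappa}R,\qquad R'\approx m^{1-l-k}R .
\]
For large $m$ this gives (a) and (b), because $R\le M^{-2}h_g\le M^{-2}h'$. It also gives (c) for branches: their footprints are centered on the midlines of the side faces, at least $h_g$ apart and at least $R$ from both ends.

For a sprout, $\rho'=\Gamma R'=\Gamma\eps_1h'$, and all the assertions follow from the choice of the base points.
\end{proof}

Choose a random chain $W_0,W_1,W_2,\dots$, passing from a tube to each child with probability $\mu'/\mu$. The chain converges to a point. Let $\nu$ be $\mu_{W_0}$ times the law of this point.

\begin{prop}\label{prop:dim}
$\dim\nu\ge n-C\delta^{n-1}$.
\end{prop}

\begin{proof}
Condition on the present tube $W\ne W_0$. By \eqref{vol}, the next tube is a branch of level $l$ with probability at most $6M^{-(n-1)(l-1)}$. Using \eqref{rule} and \eqref{sprout}, we obtain
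\begin{equation}\label{drift}
\mathbb E(\eps')^{n-1}\le\delta^{n-1}+\frac{6\eps^{n-1}}{8^{n-1}}\sum_{l\ge1}m^{-(n-1)(l-1)}+M^{-nL}\eps_1^{n-1}\le\delta^{n-1}+\tfrac12\eps^{n-1}.
\end{equation}

Let $\Theta=\mu/V$. For a branch, $\Theta'/\Theta\le(1-3M^{-(n-1)L})^{-1}$. For a sprout of order $i$, $\log(\Theta'/\Theta)\le\log(V/V')\lesssim L+i$. Hence $\log^+(\Theta'/\Theta)$ has bounded second moment, and
\[
\mathbb E\log^+(\Theta'/\Theta)\lesssim M^{-(n-1)L}+LM^{-nL}\lesssim\eps^{n-1}.
\]
Apply the strong law for martingale differences to \eqref{drift} and to this estimate. Almost surely,
\[
\limsup_{k\to\infty}\frac1k\sum_{i=1}^k\eps(W_i)^{n-1}\le2\delta^{n-1},\qquad
\limsup_{k\to\infty}\frac1k\log\Theta(W_k)\le C\delta^{n-1}.
\]
Since $L$ is bounded in terms of $\delta$, \eqref{sprout} also gives $\log(h(W_k)/h(W_{k+1}))=o(k)$ almost surely. Recall that $h(W_k)\le m^{-k}$. So there are a constant $C'$ and an event of positive probability on which, for all $k$,
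\[
\mu_{W_k}\le C'h(W_k)^{n-C\delta^{n-1}},\qquad h(W_k)^{1+\delta^{n-1}}\le C'h(W_{k+1}).
\]

Suppose a chain in this event ends in $B(x,r)$, with $r<1$. Its last tube with $h\ge r$ lies within $Ch$ of $x$ and satisfies $h^{1+\delta^{n-1}}\le C'r$. For each value of $h$ there are at most $C\delta^{1-n}$ such tubes, because they are disjoint. Summing over $h$, the part of $\nu$ coming from the event gives $B(x,r)$ mass $O(r^{n-C\delta^{n-1}})$, with a larger $C$. The mass distribution principle finishes the proof.
\end{proof}

\section{Analytic properties of the trees of tubes}\label{sec:flow}

We now construct a potential $u$ and a flow $J$ that transports mass from the origin to $\nu$. The matrix $A$ will be read off from the pair $(u,J)$.

When working with a tube $W\ne W_0$ we use coordinates in which $W=(0,\ell)\times(-R,R)^{n-1}$, with the footprint in $\{x_1=0\}$. Here $h/4\le\ell\le h/2$. Let $\rho$ be the depth of $W$. Its \textbf{socket} and \textbf{hub} are
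\[
Z_W=(-\rho,0]\times(-R,R)^{n-1},\qquad z_W=(-2\rho,0).
\]
Apart from the footprint, both lie inside the parent. For an exposed face $F$, let $d_F$ be the distance to its hyperplane. Put $d=d_W=\min_Fd_F$ and $a=\lambda^{1/\kappa}/R$. Define
\[
v_W=a\min\Big\{d,\ \frac R4\Big(2-\frac{x_1}\ell\Big)\Big\}\quad\text{in }W\cup Z_W,\qquad v_W=0\quad\text{elsewhere}.
\]
We call the second term in the minimum the \emph{plateau}. In $W\cup Z_W$ we have $ad/4\le v_W\le3aR/4$. For a child, $a'R'=a\rho'$, so $\Gamma a\le a'\lesssim a$.

For the first cube put $v_{W_0}=d\,1_{W_0}$, $Z_{W_0}=\emptyset$, $z_{W_0}=0$ and $K=\{X\in W_0:d(X)\ge1/10\}$. Finally let
\[
\Omega=\bigcup_W(W\cup Z_W),\qquad v=\max_Wv_W,\qquad u=v^\kappa .
\]

The set $\Omega$ is a bounded domain. By Lemma \ref{lem:sep} the sockets are disjoint. In $W$ we have $v=v_W$, except in the socket of a child, where $v=\max(v_W,v_{W'})$. At the inner end of that socket $v_W=a'R'>v_{W'}$. Hence $u$ is locally Lipschitz in $\Omega$. Only finitely many heights exceed any given positive number, so $u$ vanishes continuously on $\pO$. The measure $\nu$ is carried by $\pO$.

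Put $\nn=-\nabla u/|\nabla u|$. We record two facts.
\begin{enumerate}
\item[(F1)] Let $W\neq W_0$, and take a point of $(-3\rho,\ell)\times(-R,R)^{n-1}$ where $v$ is not given by a child of $W$. For almost every such point, $\nn$ is either the direction of increasing $x_1$, or the direction of increasing $|x_k|$ for some $k\ge2$ with $|x_k|\ge R/4$.
\item[(F2)] The socket of a child lies in $\{d\le\rho'\}$, at distance at least $\Gamma\rho'$ from every face of $W$ other than its own.
\end{enumerate}

A point of the socket of a child $W'$ of $W$ is \textbf{assigned} to $W'$ if $v_{W'}\ge2v_W$ there, and to $W$ otherwise. It is a \textbf{junction point} if $v_W/2<v_{W'}<2v_W$. A point in no socket is assigned to the tube containing it.

\begin{defn}
A \textbf{route} of $W$ is a curve $\gamma$, parametrized by arc length, from $z_W$ to the hub of a child $W'$. It must end with the normal segment on which $d$ decreases from $4\rho'$ to $2\rho'$. Its \textbf{balls} are $B_s=B(\gamma(s),r(s))$. Here $r(s)=c_0d(\gamma(s))$, except on the last segment, where $r$ decreases linearly to $c_0R'$.

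An arc of a route has \textbf{slope} $\sigma>0$ if, for a.e.\ $s$, we have $\gamma'(s)\cdot\nn\ge\sigma\ge2|r'(s)|$ a.e.\ in $B_s\setminus K$. It is \textbf{steep} if $\sigma\gtrsim1$.
\end{defn}

The small constant $c_0$ is chosen last, depending only on $n$. The lower bounds for $\gamma'\cdot\nn$ below do not depend on it. So on steep arcs the condition $\sigma\ge2|r'|$ is automatic.

\begin{lemma}\label{lem:up}
Let $X\notin K$ be assigned to $W$. There is a steep polygonal arc, with a bounded number of sides, from $z_W$ to $X$. It consists of an initial part, on which $d\ge R/8$, and a final part, on which $|\gamma-X|+d(X)\lesssim d(\gamma)$. If $X\in W$ is not a junction point, then $v=ad$ on the balls of the final part.
\end{lemma}

\begin{proof}
If $X\in Z_W$, take the segment $[z_W,X]$ as the final part. Its balls miss the sockets of the children by (F2). It is steep by (F1), because $\rho\sim R$.

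Next let $X\in W$ be a point that is not a junction point, and put $t=d(X)$. We describe the arc backwards. Starting from $X$, at time $s$ move away at unit speed from every exposed face $F$ with $d_F(X)\le2(t+s)$. Then $d=t+s$ along the path, and the remaining faces have $d_F>2d$. Stop at the first point $Y$ with $d(Y)\ge R/8$.

While only one face is involved, the path is normal to it. Along such a line the function $v_{W'}$ of a child grows by a factor of at most $3/2$, and it never exceeds $\frac34a\rho'$. Since $v_{W'}(X)\le at/2$, we get $v_{W'}\le(\frac34+Cc_0)ad$ on the balls. Once two faces are involved, the balls miss the sockets of the children by (F2). The function of the parent is at most $Cc_0ad$ on the balls. Thus $v=ad$ there, and this part is steep.

From $Y$ go straight to $(y_1-R,0)$, and then along the axis to $z_W$. These two sides are steep by (F1). If $W=W_0$, go straight from $Y$ to the origin; the balls then lie in $K$.

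Finally, let $X$ be a junction point in $Z_{W'}$. Take the arc just constructed for the point $z_{W'}$, followed by the segment $[z_{W'},X]$. This segment is steep by (F1) applied to $W'$.
\end{proof}

The arc of Lemma \ref{lem:up} for $X=z_{W'}$ is a route. We call it the \textbf{trunk} of $W'$.

\begin{lemma}\label{lem:down}
Let $X\notin K$ be assigned to $W$, and put $t=d(X)$. There is an arc from $X$ to the hub of a child $W'$, along which $d\sim t$. It begins with a steep segment of length $\sim t$, and its length in any ball of radius $t$ is $\lesssim t$. Moreover, one of the following holds.
\begin{enumerate}
\item[(S)] $W'$ is a sprout with $\rho'\sim t$, and the arc is steep and has length $\lesssim t$.
\item[(B)] $W'$ is a branch of level $l$ with $m^{-l}R\sim t$. The arc has length $\lesssim D$ and slope $\gtrsim t/D$, where $D=M^{-l}h+R_*$ and $R_*$ is the radius of the parent of $W$. After the first segment, $v=ad$ on its balls.
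\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be an exposed face and let $\tau\le R/10$. Let $F(\tau)$ be the set of points of $F$ at distance at least $2\tau$ from its edges, and at least $\tau$ from the footprints of the children with $\rho'\ge\tau/10$. By Lemma \ref{lem:sep}(c), $F(\tau)$ is a box with finitely many cubes removed. These cubes are at distance at least $100\tau$ from each other and from the boundary of the box.

Since $n-1\ge2$, a segment can be diverted around these cubes. So shortest paths in $F(\tau)$ have length comparable to the distance between their endpoints. In particular their length in any ball of radius $C\tau$ is $\lesssim\tau$.

Call a point \emph{clear at depth $\tau$} if it lies over $F(\tau)$ with $d_F=\tau$. By (F2), $v=ad_F$ within distance $\tau/10$ of any point that lies over $F(\tau)$ with $\tau/2\le d_F\le\tau$. So from a clear point we can follow a shortest path in $F(\tau)$, of length $\mathcal L$, while $d_F$ decreases linearly to $\tau/2$. We call this a \emph{slide}. Its slope is $\sigma\sim\tau/(\tau+\mathcal L)$, and $|r'|=c_0\sigma$ on it.

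\emph{Step 1: reaching a clear point.} Choose $F$ with $d_F(X)=t$, and put $\tau=t/10$. The first segment moves $X$ by $9t/10$ towards $F$. The other coordinates change as follows.

Suppose no socket of a child with $\rho'\ge t/100$ is within $10t$ of $X$. Move each of the other coordinates by $t/2$ towards the nearer exposed face. There is one exception: if $W\ne W_0$ and $x_1<t$, move $x_1$ to $2t$ instead. In that case $x_1\ge-Ct$, because $X$ is assigned to $W$. The balls of this segment miss the sockets of the children. The segment is steep by (F1), or directly if $W=W_0$, and its endpoint is clear at depth $\tau$.

Suppose instead that such a socket $Z_{W'}$ exists. By (F2) and Lemma \ref{lem:sep}(c), it stands on $F$ and is at distance at least $10^4t$ from the other faces and from the other such sockets on $F$. Move each of the other coordinates by $t$ away from the axis of $W'$. The segment is steep by (F1) applied to $W'$. If $X\in Z_{W'}$, then $a'd_{W'}(X)/4<2at$, so $d_{W'}(X)\le8t/\Gamma$. If $X$ lies over the footprint but outside the socket, then $R'\le t/\Gamma$. In every case the endpoint projects at least $t/2$ away from the footprint, so it is clear at depth $\tau$.

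\emph{Step 2: the case $\tau<16m^{1-L}R$.} Let $i\geq1$ be least with $s_i\le\tau/100$; then $s_i\sim\tau$. Within $C\tau$ of the present point, $F(\tau)$ contains a cube of side $2\tau$. If its center is not $i$-admissible, it is within $s_i$ of the footprint of a branch or of a sprout of lower order. That footprint has radius less than $\tau/\Gamma$. Such footprints are more than $10s_i$ apart, so a point at distance exactly $s_i$ from it is $i$-admissible. By maximality, the cube contains the base point of a sprout $W'$ of order $i$.

Slide to this point, and then descend along the normal to $z_{W'}$. Since $R'\sim\tau$ and $c_0$ is small, the balls of the descent stay over the footprint of $W'$ and miss all sockets. This gives (S).

\emph{Step 3: the case $\tau\ge16m^{1-L}R$.} Here $L\ge2$, so $W$ is a branch. Let $l\le L$ be least with $16m^{1-l}R\le\tau$.

If $F$ is the end face $\{x_1=\ell\}$, first slide to a point at distance $2\tau$ from a side face $F'$. Then move straight to the point with $d_F=\tau/4$ and $d_{F'}=\tau/16$, leaving the other coordinates fixed. By (F2), this segment is steep and its endpoint is clear at depth $\tau/16$ for $F'$. So we may assume that we are at a clear point of a side face, at depth $\tau'\in\{\tau,\tau/16\}$.

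Outside $N(p)$, the nodes of level $l$ have gaps of at most $2M^{-l}h$, and $\diam N(p)\lesssim R_*$. Hence our side face carries a branch $W'$ of level $l$ within distance $CD$. By Lemma \ref{lem:sep}(a), this branch and all sprouts have depth less than $\tau'/10$. The center of its footprint is at least $R$ from the edges and from the other branches. So we can slide to it and descend as in Step 2. This gives (B).
\end{proof}

For a route $\gamma$, with slope $\sigma(s)$ at $\gamma(s)$, define
\[
J_\gamma(Y)=\int\Big(\gamma'(s)+r'(s)\frac{Y-\gamma(s)}{r(s)}\Big)\frac{1_{B_s}(Y)}{|B_s|}\,ds,\qquad
\Phi_\gamma(Y)=\int\frac{1_{B_s}(Y)}{\sigma(s)|B_s|}\,ds .
\]
Put $B_W=B(z_W,c_0R)$. Differentiating $\fint_{B_s}\varphi$ in $s$ shows that, for $\varphi$ locally Lipschitz in $\Omega$,
\begin{equation}\label{div}
\int J_\gamma\cdot\nabla\varphi=\fint_{B_{W'}}\varphi-\fint_{B_W}\varphi .
\end{equation}

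We now choose the routes of $W$ and their weights. Write $U(t)=(at)^\kappa$. By Vitali's lemma, select points $X\notin K$ assigned to $W$ such that the balls $B(X,c_0d(X)/10)$ are disjoint and the balls $B(X,c_0d(X)/2)$ cover all such points. For each selected $X$, join the arcs of Lemmas \ref{lem:up} and \ref{lem:down}. Give the resulting route the weight $c_2U(t)t^{n-2}$, where $t=d(X)$.

Only boundedly many of these routes end at a given sprout, and each of them has weight $\lesssim c_2\mu'$. The routes that end at branches of level $l$ have $t\sim m^{-l}R$. By \eqref{lam} and Lemma \ref{lem:sep}(a), their total weight is
\[
\lesssim c_2\,hR^{n-2}\,\frac{U(t)}t\sim c_2\,\lambda hR^{n-3}M^{-nl}\lesssim c_2\mu'
\]
for any branch of that level. So we can fix $c_2=c_2(n)$ such that each child receives at most $\mu'$. We give the remainder of $\mu'$ to its trunk. The routes of $W$ then have total weight $\mu$.

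Let $J$ and $\Phi$ be the weighted sums of $J_\gamma$ and $\Phi_\gamma$ over the routes of all tubes. A route of $W$ has length $\lesssim h$, so the sum defining $J$ converges in $L^1$.

\begin{prop}\label{prop:cone}
Almost everywhere in $\Omega\setminus K$,
\[
|\nabla u|\lesssim J\cdot\nn\qquad\text{and}\qquad|J|^2\lesssim\delta^{-2}|\nabla u|\,J\cdot\nn .
\]
\end{prop}

\begin{proof}
Outside $K$, each $J_\gamma\cdot\nn$ is at least $\frac12\int\sigma(s)1_{B_s}|B_s|^{-1}ds$. On the ball $B(X,c_0t/2)$ of a selected point, the route through $X$ alone contributes $\gtrsim U(t)/t\gtrsim|\nabla u|$. This proves the first inequality.

By Cauchy--Schwarz, $|J|^2\lesssim\Phi\,J\cdot\nn$. So it suffices to prove that $\Phi\lesssim\delta^{-2}|\nabla u|$. A point of a tube is reached only by the routes of that tube and of at most one child. We may therefore fix $W$ and a point $Y$ in a ball of one of its routes. Put $t=d(Y)$. Then $v(Y)\gtrsim at$. Hence $|\nabla u(Y)|\gtrsim U(t)/t$ unless $v$ is given at $Y$ by a plateau, and $|\nabla u(Y)|\gtrsim\delta U(t)/t$ in all cases. An arc of weight $w$ and slope $\sigma$ contributes $\lesssim w\sigma^{-1}t^{1-n}$ to $\Phi(Y)$. We split the arcs into four groups.

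(1) \emph{Initial parts.} Their total weight is at most $\mu$. By \eqref{lam} they contribute $\lesssim\mu R^{1-n}\le\delta^{-2}\lambda/h$. On their balls $|\nabla u|\gtrsim\lambda/h$. For $W_0$ these balls lie in $K$.

(2) \emph{Final parts of the trunks of branches.} Boundedly many of these reach $Y$, and those have $\rho'\lesssim t$. By \eqref{lam}, each has weight at most $\mu'\le\delta^{-2}\lambda'(R')^{n-2}\lesssim\delta^{-2}U(t)t^{n-2}$. On their balls $v=ad$, so the required bound holds.

(3) \emph{All other final parts, the first segments in Lemma \ref{lem:down}, and the arcs of type (S).} If such an arc reaches $Y$, it comes from a selected point or from the hub of a sprout within $Ct$ of $Y$, at which $d\sim t'\lesssim t$. Its weight is $\lesssim U(t')(t')^{n-2}$. For each dyadic $t'$ there are $\lesssim(t/t')^{n-1}$ such points. Since $\kappa>1$, the total contribution is $\lesssim U(t)/t\lesssim\delta^{-1}|\nabla u(Y)|$.

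(4) \emph{The rest of the arcs of type (B).} Those reaching $Y$ come from selected points within $CD$ of $Y$ at which $d\sim t\sim m^{-l}R$. There are $\lesssim DR^{n-2}t^{1-n}$ such points. They contribute
\[
\lesssim\frac{DR^{n-2}}{t^{n-1}}\cdot\frac Dt\cdot\frac{U(t)}t\sim\Big(\frac DR\Big)^2M^l\,|\nabla u(Y)| .
\]
Every tube has $M^L\le\delta^{-1}$. Applied to the parent of $W$, this gives $R_*/R\lesssim\delta^{-1/n}$. Therefore
\[
(D/R)^2M^l\lesssim\eps^{-2}M^{-l}+\delta^{-1-2/n}\lesssim\delta^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:sharp}]
Multiply $u$ by a small dimensional constant, so that $-J\cdot\nabla u\ge2|\nabla u|^2$ in $\Omega\setminus K$. Put $G=-J-\nabla u$. Define
\[
A=I+\frac{G\otimes G}{G\cdot\nabla u}\quad\text{in }\Omega\setminus K,\qquad A=I\quad\text{elsewhere}.
\]
Then $A$ is symmetric and $A\nabla u=-J$ in $\Omega\setminus K$. Since $G\cdot\nabla u\ge-\frac12J\cdot\nabla u$, Proposition \ref{prop:cone} gives $I\le A\le C\delta^{-2}I$.

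The field $J$ is bounded on $K$. By \eqref{div} with $\varphi=u$, we have $-\int J\cdot\nabla u\lesssim\sum_W\mu_W\lambda_W$. This is finite because $\lambda'\le\lambda/2$. Hence $J\in L^2$ and $u\in W^{1,2}_0(\Omega)$. Summing \eqref{div} over all routes gives
\[
\int J\cdot\nabla\varphi=\int\varphi\,d\nu-\mu_{W_0}\fint_{B_{W_0}}\varphi,\qquad\varphi\in C_c^\infty(\R^n).
\]
For $\varphi\in W_0^{1,2}(\Omega)$ the same identity holds without the term in $\nu$.

Let $\varphi\ge0$ be smooth, and let $w$ solve $\divg(A\nabla w)=0$ with $w-\varphi\in W^{1,2}_0(\Omega)$. Since $\int_\Omega A\nabla u\cdot\nabla w=0$,
\[
\int\varphi\,d\nu=\mu_{W_0}\fint_{B_{W_0}}w+\int_K(J+\nabla u)\cdot\nabla w\le C_\delta\,w(0)=C_\delta\int\varphi\,d\omega_A^0 .
\]
The inequality follows from those of Caccioppoli and Harnack. Thus $\nu\le C_\delta\,\omega^0_A$, and Proposition \ref{prop:dim} gives $\dim\omega_A\ge n-C\delta^{n-1}$.

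For large $\Lambda$, take $\delta$ to be a suitable multiple of $\Lambda^{-1/2}$. For the remaining $\Lambda$, use $b_n(\Lambda)\le1$.
\end{proof}

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

We return to the Euclidean norm, and $u$ is again the Green function. In this section $C$ is an absolute constant. Let $P_t$ denote convolution with the Gaussian of covariance $tI$.

\begin{lemma}\label{lem:max}
For $f\in W^{1,2}(\R^n)$ put $f^\sharp(y)=\sup_{t>0}t^{-1/2}P_t(|f-f(y)|)(y)$. Then $\|f^\sharp\|_2\le C\|\nabla f\|_2$.
\end{lemma}

\begin{proof}
The Gaussian $L^1$ Poincar\'e inequality \cite{Pi} gives $P_t(|f-P_tf(y)|)(y)\le C\sqrt t\,P_t|\nabla f|(y)$. The maximal operator $\sup_tP_t$ is bounded on $L^2$ with an absolute constant \cite{St}. Finally, $t^{-1/2}|P_tf-f|\le(\int_0^\infty|\partial_sP_sf|^2ds)^{1/2}$. By Plancherel, the right side has $L^2$ norm $\frac12\|\nabla f\|_2$.
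\end{proof}

Suppose $\dim\omega>n-b$, where $0<b\le1/\Lambda$. It suffices to show that $b\ge e^{-C\Lambda}$. Take $E$ from Lemma \ref{lem:E} with $s=n-b$. Multiply $u$ and $\omega$ by a constant so that $\mu=\omega|_E$ is a probability measure. Choose $\chi,\tilde\chi\in C_c^\infty(\R^n\setminus\{X_0\})$ with values in $[0,1]$, such that $\chi=1$ near $E$, $\tilde\chi=1$ on $\spt\chi$, and $\int\tilde\chi\,d\omega\le2$. Put
\[
\rho_t=P_t\mu,\qquad\theta_t=t\rho_t,\qquad I(t)=t\int\frac{|\nabla\rho_t|^2}{\rho_t},\qquad O_t=\{u\ge\theta_t/16\},
\]
and write
\[
\langle F\rangle=\limsup_{N\to\infty}\frac1N\int_{e^{-N}}^1F(t)\,\frac{dt}t .
\]
The terms $O(1)$ and $o(1)$ may depend on everything except $t$ and $N$. We shall bound $\langle\int_{O_t}\rho_t\rangle$ from above and from below.

\smallskip\noindent\emph{Step 1: two averaged estimates.} The growth bound on $\mu$ gives $\rho_t\le O(1)t^{-b/2}$. Also $t\frac d{dt}\int\rho_t\log\rho_t=-\frac12I(t)$. Hence $\langle I\rangle\le b$. Now let
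\[
D(t)=\int\chi\,\frac{\theta_t\,A\nabla u\cdot\nabla u}{(u+\theta_t)^2}.
\]
Use the test function $\chi\theta_t/(u+\theta_t)$ in \eqref{riesz}; its boundary values are $\chi$. The term containing $\nabla\chi$ tends to $0$ with $t$, by dominated convergence. Cauchy--Schwarz then gives $D\le2+\sqrt{\Lambda ID}+o(1)$. So $D\le4+\Lambda I+o(1)$, and $\langle D\rangle\le5$.

\smallskip\noindent\emph{Step 2: the upper bound.} Put
\[
w=\frac u{u+\theta_t},\qquad\Psi=\log\Big(1+\frac u{\theta_t}\Big)-w,\qquad\mathcal F(t)=\int\chi\rho_t\log\Big(1+\frac u{\theta_t}\Big).
\]
The heat equation gives
\[
\int\chi\rho_tw=-t\mathcal F'(t)-\frac t2\int\nabla(\chi\Psi)\cdot\nabla\rho_t,\qquad\text{where}\quad
\nabla\Psi=\frac{w\nabla u}{u+\theta_t}-w^2\frac{\nabla\rho_t}{\rho_t}.
\]
On $\spt\nabla\chi$ we have $\Psi=O(1/t)$, while $\nabla\rho_t$ is exponentially small. Therefore
\[
\int\chi\rho_tw\le-t\mathcal F'+\tfrac12\sqrt{DI}+\tfrac12I+o(1).
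\]
By Lemma \ref{lem:E}, $\int_{\spt\chi}u\rho_t\le O(1)t^{1-b/2}$. Since $1+u/\theta_t\le(1+u/t)(1+1/\rho_t)$, Jensen's inequality gives $0\le\mathcal F(t)\le\frac b2\log\frac1t+O(1)$. Hence $\langle\int\chi\rho_tw\rangle\le3\sqrt b$. On $O_t$ we have $w\ge1/17$, and $\int(1-\chi)\rho_t=o(1)$. So
\begin{equation}\label{small}
\Big\langle\int_{O_t}\rho_t\Big\rangle\le51\sqrt b .
\end{equation}

\smallskip\noindent\emph{Step 3: the flux away from $O_t$.} Let $T_t=\{P_t1_{O_t}\ge1/4\}$. We claim that
\begin{equation}\label{flux}
\Big\langle t^{-1/2}\int_{\R^n\setminus T_t}\chi|A\nabla u|\Big\rangle\le C\sqrt\Lambda .
\end{equation}
Fix $N$. By Cauchy--Schwarz, the set $\{u\le\theta_{2t}\}$ contributes at most $(8\Lambda D(2t))^{1/2}$ to the quantity in brackets. By \eqref{cacc}, the set $\{u\le8e^{-N}\}$ contributes $O(1)e^{-N/2}t^{-1/2}$, whose integral against $dt/t$ over $(e^{-N},1)$ is $O(1)$.

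It remains to consider $y\in\spt\chi\setminus T_t$ with $u(y)>\max(\theta_{2t}(y),8e^{-N})$. Let $z$ be Gaussian with mean $y$ and covariance $tI$. By Markov's inequality, $\rho_t(z)\le4\rho_{2t}(y)$ with probability at least $3/4$. Also $z\notin O_t$ with probability at least $3/4$. So $u(z)<u(y)/8$ with probability at least $1/2$. For $f=\tilde\chi\sqrt{u+e^{-N}}$, this gives $\sqrt{u(y)}\le4\sqrt t\,f^\sharp(y)$.

Integrating $t^{-3/2}\,dt$ over such $t$, and then using Lemma \ref{lem:max}, we bound the remaining contribution by
\[
8\int_{\{u>8e^{-N}\}}\chi f^\sharp\frac{|A\nabla u|}{\sqrt u}\le C\sqrt\Lambda\,\big(S+O(1)\big),
\qquad S=\int\tilde\chi\,\frac{A\nabla u\cdot\nabla u}{u+e^{-N}} .
\]
Test \eqref{riesz} with $\tilde\chi\log(u+e^{-N})$. By dominated convergence, $S=N\int\tilde\chi\,d\omega+o(N)\le2N+o(N)$. This proves \eqref{flux}.

\smallskip\noindent\emph{Step 4: the lower bound.} Let $\zeta_t=\min\{1,\dist(\cdot,T_t)/(H\sqrt t)\}$, and test \eqref{riesz} with $\chi\zeta_t$. Each point of $\Omega$ lies in $T_t$ for all small $t$, so the term containing $\nabla\chi$ is $o(1)$. Since $\nabla\zeta_t=0$ a.e.\ on $T_t$, \eqref{flux} gives $\langle\int\zeta_t\,d\mu\rangle\le C\sqrt\Lambda/H$. Choose $H=2C\sqrt\Lambda$, so that this bound is $1/2$.

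If $\zeta_t(x)<1$, there is $y\in T_t$ with $|x-y|<H\sqrt t$. Cauchy--Schwarz, applied to the ratio of the two Gaussian densities, gives
\[
\tfrac1{16}\le\big(P_t1_{O_t}(y)\big)^2\le e^{H^2}P_t1_{O_t}(x).
\]
Since $\int_{O_t}\rho_t=\int P_t1_{O_t}\,d\mu$, we obtain $\langle\int_{O_t}\rho_t\rangle\ge e^{-H^2}/32$. Together with \eqref{small}, this gives $b\ge e^{-C\Lambda}$. \qed

\section{Regular coefficients: reduction to the Laplacian}\label{sec:reg}

As in \cite{TZ}, we blow up to an operator with constant coefficients. Blow-ups at typical points are also the basis of \cite{BJ}. The scales must be chosen so that the dimension survives in the limit, and for this we use a version of Pliss's selection argument \cite{Pl}.

\begin{lemma}\label{lem:pliss}
Let $E$ be as in Lemma \ref{lem:E} for the exponent $s+\alpha$, where $s,\alpha>0$. There are arbitrarily small $r>0$, each with a number $m>0$ and a compact set $F\subset E$, such that $\diam F\le r/100$ and
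\[
\omega(F)\ge c(n)\alpha^2m,\qquad\omega(B(q,tr))\le(2t)^sm\quad\text{for }q\in F,\ 0<t\le1 .
\]
\end{lemma}

\begin{proof}
For $r=2^{-k}$, consider the cubes $Q$ that meet $E$ in a grid of cubes of diameter $r/100$. Let $Q^*$ be the $r$-neighborhood of $Q$. Since $E$ is compact, $\sum\omega(Q^*)\le C(n)\omega(E)$ for large $k$. Put
\[
\xi_k(q)=\log_2\frac{\omega(B(q,2^{-k}))}{\omega(B(q,2^{-k-1}))},\qquad S_k(q)=-\log_2\omega(B(q,2^{-k}))-sk .
\]
On $Q$ we have $2^{\xi_k}\le\omega(Q^*)/\omega(Q)$. Hence $\int_E\xi_k^2\,d\omega\le C(n)\omega(E)$ for large $k$.

On $E$ we have $S_k\ge\alpha k-O(1)$, so the same bound holds for $S_k^*=\min_{j\ge k}S_j$. Let $E_k=\{q\in E:S_k=S_k^*\}$. Then $S^*_{k+1}-S_k^*\le\xi_k1_{E_k}$. Sum over $k$, integrate over $E$, and apply Cauchy--Schwarz. This gives $\omega(E_k)\ge c\alpha^2\omega(E)$ for infinitely many $k$.

For each such large $k$, some cube satisfies $\omega(E_k\cap Q)\ge c'\alpha^2\omega(Q^*)>0$. Take $m=\omega(Q^*)$, and let $F\subset E_k\cap Q$ be a compact set with at least half of its measure.
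\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Suppose the first assertion fails for some $\eps$. Then there is a counterexample $(\Omega_j,A_j)$ for each $\eta=1/j$. Put $s=n-b_n+\eps/2>n-1$. For each $j$, take $E$ from Lemma \ref{lem:E} with exponent $s+\eps/2$. The exceptional set is null for $\omega|_E$. After shrinking $E$, we may assume that $\osc(q,r)\le2/j$ for all $q\in E$ and all small $r$.

Apply Lemma \ref{lem:pliss}, choose $q\in F$, and set
\[
u_j(Z)=\frac{r^{n-2}u(q+rZ)}m,\qquad\omega_j(S)=\frac{\omega(q+rS)}m,\qquad F_j=\frac{F-q}r .
\]
By Lemma \ref{lem:sup}, $u_j\le C\dist(\cdot,F_j)^{s-n+2}$ in $B(0,1/4)$, with $C$ independent of $j$. By \eqref{cacc}, the $u_j$ are bounded in $W^{1,2}(B(0,1/8))$.

Pass to a subsequence along which $u_j\rightharpoonup v$, $\omega_j\rightharpoonup\nu$, and $F_j\to F_\infty$ in the Hausdorff distance. We may also assume that the minimizing constant matrices in $\osc(q,r)$ converge to some $A_*$. Since $\nabla u_j=0$ a.e.\ outside the rescaled domain, \eqref{riesz} passes to the limit. So in $B(0,1/8)$ we have
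\[
\divg(A_*\nabla v)=\nu,\qquad0\le v\le C\dist(\cdot,F_\infty)^{s-n+2}.
\]
Moreover $\nu(F_\infty)>0$, and $\nu(B(x,t))\le(2t)^s$ for $x\in F_\infty$ and small $t$. In particular $\dim\nu|_{F_\infty}\ge s$.

Let $\psi$ be the equilibrium potential of $F_\infty$ for $A_*$, and let $\mu=-\divg(A_*\nabla\psi)$. By the maximum principle, $w=C'(1-\psi)-v\ge0$ in $B=B(0,1/10)$ for large $C'$. Also $w=0$ quasi-everywhere on $F_\infty$. For $0\le\varphi\in C_c^\infty(B)$ and $\tau>0$,
\[
\int\varphi\Big(1-\frac w\tau\Big)_+d(C'\mu-\nu)\ge-\int\Big(1-\frac w\tau\Big)_+A_*\nabla w\cdot\nabla\varphi .
\]
The right side tends to $0$ with $\tau$, because $\nabla w=0$ a.e.\ on $\{w=0\}$. Neither measure charges sets of zero capacity. Hence $\nu\le C'\mu$ on $F_\infty$, and $\dim\mu\ge s>n-b_n$. After a linear change of variables, $\mu$ is equivalent to the harmonic measure of the unbounded component of the complement of a compact set. This contradicts the definition of $b_n$.

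The remaining assertions follow. First, $\osc(q,r)\le C(n)(\Lambda-1)$ always, so $b_n(\Lambda)\to b_n$ as $\Lambda\to1$. If $A\in C(\overline\Omega)$, then $\osc(q,r)\to0$ at every $q$. If $A$ agrees in $\Omega$ with a matrix in $W^{1,1}(\R^n)$, then $\mathcal H^{n-1}$-a.e.\ $q$ is a Lebesgue point of that matrix \cite{EG}. Taking for $A_0$ the admissible matrix nearest to the Lebesgue value shows that $\osc(q,r)\to0$ at such $q$.
\end{proof}

\end{document}
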